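\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\bX}{\bar X}
\newcommand{\hX}{\hat X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Convergence to equilibrium for mean field coupled Lorenz flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an infinite population of classical Lorenz oscillators interacting
through a mean field. For weak coupling there is exactly one physical stationary
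state: it attracts all absolutely continuous states near the attractor, and smooth
ones exponentially fast. For linear coupling of any strength, the dispersion relation
of Ott, So, Barreto and Antonsen decides the nonlinear stability of the incoherent
state, except in the marginal case.
\end{abstract}

\maketitle

\section{Introduction}

A population of $n$ identical oscillators with all-to-all interaction is described by
\[
  \dot x_k = X(x_k) + \frac{\eps}{n} \sum_{l=1}^n V(x_k, x_l) .
\]
The vector field $X$ drives an isolated oscillator, $V$ is the interaction and $\eps$
measures its strength. In the limit $n \to \infty$ the state of the population is a
probability measure $\nu_t$, which solves the Vlasov equation~\cite{D79}
\begin{equation}\label{eq:vlasov}
  \partial_t \nu_t + \dv\bigl( (X + \eps V[\nu_t])\, \nu_t \bigr) = 0,
  \qquad V[\nu](x) = \int V(x,x') \, d\nu(x') .
\end{equation}

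In discrete time, the long time behaviour of weakly coupled chaotic systems is
understood for expanding maps after Keller~\cite{K00}, for Anosov diffeomorphisms after
Bahsoun, Liverani and S\'elley~\cite{BLS23}, and for intermittent maps after Bahsoun and
Korepanov~\cite{BK24}. Abstract criteria are given by Galatolo~\cite{G22} and, for
strong coupling, by Castorrini, Galatolo and Tanzi~\cite{CGT24}. Much less is known for
flows. The closest result is due to Chaubet, Han-Kwan and Rivi\`ere~\cite{CHR24}, who
prove exponential convergence for Anosov geodesic flows and smooth data, with a coupling
that is small in terms of the data. See also Castorrini~\cite{C26} for the mean field
limit of a thermostatted billiard. On the physics side, Ott, So, Barreto and
Antonsen~\cite{OSBA} derived a formal criterion for the onset of synchronization and
tested it numerically on ensembles of Lorenz systems.

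Here we treat the classical Lorenz equations
\begin{equation}\label{eq:lorenz}
  X(x) = \bigl( 10(x_2 - x_1),\ 28 x_1 - x_2 - x_1 x_3,\ x_1 x_2 - \tfrac83 x_3 \bigr) .
\end{equation}
The proofs cover a class of singular hyperbolic flows (see Section~\ref{sec:main}), but
in this introduction we stay with~\eqref{eq:lorenz}. Let $F_t$ be the flow, $\Lambda$
the Lorenz attractor~\cite{T02}, $\cB$ its basin of attraction and $\mu$ its SRB measure.
It is known that $\mu$ mixes exponentially~\cite{AM16} and depends continuously on the
vector field~\cite{AS14,BR19}. This is not enough for~\eqref{eq:vlasov}, because the mean
field is a time-dependent force, and the response to it has to be Lipschitz.

We measure weak convergence by
$d(\nu,\nu') = \sup \{ |\nu(\psi) - \nu'(\psi)| : \|\psi\|_{C^2} \le 1 \}$.

\begin{thm}\label{thm:L1}
Let $V \colon \R^3 \times \R^3 \to \R^3$ be smooth and $Q \subset \cB$ compact. There are
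$\eps_0, c, C > 0$ such that for $|\eps| \le \eps_0$ equation~\eqref{eq:vlasov} has a
stationary solution $\mu_\eps$ with
\[
  \lim_{t \to \infty} d(\nu_t, \mu_\eps) = 0
\]
for every absolutely continuous probability measure $\nu_0$ on $Q$. If $\nu_0$ has a
density $\rho \in C^1(\R^3)$, then $d(\nu_t, \mu_\eps) \le C \|\rho\|_{C^1} e^{-ct}$.
\end{thm}

The model of~\cite{OSBA}, for identical oscillators, is~\eqref{eq:vlasov} with
\begin{equation}\label{eq:osba}
  \eps V[\nu] = S \Bigl( \int x \, d\mu - \int x \, d\nu \Bigr) ,
\end{equation}
where $S$ is a $3 \times 3$ matrix of any size. Now $\mu$ itself is stationary, and is
called the \emph{incoherent state}. The dispersion function is
\[
  \Delta(z) = \det \Bigl( I + \int_0^\infty e^{-zt} M(t) S \, dt \Bigr),
  \qquad M(t) = \int DF_t \, d\mu .
\]
Fix a smooth probability density $\rho$ supported sufficiently close to $\Lambda$. By a
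\emph{$\delta$-perturbation} of $\mu$ we mean a state obtained by transporting $\rho$,
for a time of at least $1/\delta$, along a vector field $X + Y_t$ with
$\sup_t \|Y_t\|_{C^8} \le \delta$. Such states tend to $\mu$ as $\delta \to 0$,
see~\eqref{eq:near}.

\begin{thm}\label{thm:L2}
The matrix $M(t)$ decays exponentially. Moreover, for the coupling~\eqref{eq:osba}:
\begin{enumerate}
\item If $\Delta$ has no zeros with $\operatorname{Re} z \ge 0$, then there are $c, C > 0$
such that $d(\nu_t,\mu) \le C \delta e^{-ct}$ whenever $\delta$ is small and $\nu_0$ is a
$\delta$-perturbation of $\mu$.
\item If $\Delta$ has a zero with $\operatorname{Re} z > 0$, then there is $c > 0$ such
that for every $\delta > 0$ some $\delta$-perturbation $\nu_0$ has
$\sup_{t \ge 0} d(\nu_t,\mu) \ge c$.
\end{enumerate}
\end{thm}

\begin{rmk}
In Theorem~\ref{thm:L1} the threshold $\eps_0$ does not depend on the regularity of
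$\nu_0$. Absolute continuity cannot simply be dropped, since a suitable point mass near
the origin is also stationary.
\end{rmk}

\begin{rmk}
The exponential decay of $M(t)$ is conjectured in~\cite[Section~IV\,A]{OSBA}. That paper
also allows a distribution of parameters among the oscillators. We consider neither this
nor the system with finite $n$.
\end{rmk}

\begin{rmk}
The proof combines two estimates for the forced flow. The first says that two derivatives
across the stable leaves grow at an arbitrarily small exponential rate. It uses norms of
Gou\"ezel and Liverani~\cite{GL06}, with the flow direction treated as by Butterley and
Liverani~\cite{BL07}. The second is memory loss at a fixed rate. For it we show that the
quotient by the stable leaves is virtually expanding in the sense of Tsujii~\cite{Ts22};
compare DeWitt and Dolgopyat~\cite{DD25}. The idea of using the equilibrium to rule out
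integrability is due to Luzzatto, Melbourne and Paccaut~\cite{LMP05}.
\end{rmk}

Section~\ref{sec:main} contains the assumptions and the general theorems, which are proved
in Section~\ref{sec:proofs}. In Section~\ref{sec:example} we check the assumptions
for~\eqref{eq:lorenz} and deduce Theorems~\ref{thm:L1} and~\ref{thm:L2}.

\section{Assumptions and results}\label{sec:main}

Let $X$ be a compactly supported smooth vector field on $\R^3$ with flow $F_t$. Let
$\Lambda$ be a compact attracting set with basin $\cB$. We assume the following.
\begin{enumerate}
\item\label{a:hyp} $\dv X < 0$ on $\Lambda$, and there is a continuous invariant splitting
$T_\Lambda \R^3 = E^s \oplus E^{cu}$ with $\dim E^s = 1$ such that, for some $a, C > 0$,
$\eta \in (0,1)$ and all $t \ge 0$, at every point of $\Lambda$
\begin{gather}
  \|DF_t|_{E^s}\| \le C e^{-at}, \qquad |\det DF_t|_{E^{cu}}| \ge C^{-1} e^{at}, \notag \\
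  \|DF_t|_{E^s}\| \, \|(DF_t|_{E^{cu}})^{-1}\| \, \|DF_t|_{E^{cu}}\|^{1+\eta}
  \le C e^{-at} . \label{eq:bunch}
\end{gather}
\item\label{a:eq} The only zero of $X$ in $\Lambda$ is the origin. Its eigenvalues are
$\beta_1 > 0 > -\beta_2 > -\beta_3$, and $\beta_1 > 3 \beta_2$.
\item\label{a:mix} There is a mixing invariant probability measure $\mu$ such that
$t^{-1} \int_0^t \delta_{F_s x} \, ds \to \mu$ weakly for Lebesgue almost every $x \in \cB$.
\item\label{a:dense} The stable manifold $W^s(0)$ is dense in $\cB$. So is the set of points
whose forward orbit meets the local strong stable manifold of a point of
$W^u(0) \setminus \{0\}$.
\end{enumerate}

Below, $K$ is a small compact neighbourhood of $\Lambda$, chosen in Section~\ref{sec:fol}.
The functions $V$, $Z_j$, $q_i$ are smooth and bounded together with their derivatives.
Then~\eqref{eq:vlasov} has a unique solution, which depends continuously on $\nu_0$ in the
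weak topology~\cite{D79}.

\begin{thm}\label{thm:weak}
The conclusion of Theorem~\ref{thm:L1} holds with $Q = K$.
\end{thm}

For vector fields $Z_1, \dots, Z_p$ and observables $q = (q_1, \dots, q_p)$, put
\begin{gather}
  \eps V[\nu] = \sum_j \bigl( \nu(q_j) - \mu(q_j) \bigr) Z_j , \label{eq:finite} \\
  R_{ij}(t) = \int Z_j \cdot \nabla (q_i \circ F_t) \, d\mu, \qquad
  \Delta(z) = \det \Bigl( I - \int_0^\infty e^{-zt} R(t) \, dt \Bigr) . \notag
\end{gather}

\begin{thm}\label{thm:strong}
The matrix $R(t)$ decays exponentially. Parts (a) and (b) of Theorem~\ref{thm:L2} hold for
the coupling~\eqref{eq:finite}, with $\rho$ supported in $K$.
\end{thm}

\section{Proofs}\label{sec:proofs}

Both theorems follow from Propositions~\ref{prop:memory} and~\ref{prop:response}, in which
the mean field is replaced by an arbitrary small force.

A \emph{forcing} is a piecewise continuous map $t \mapsto Y_t \in C^8(\R^3,\R^3)$, and
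$\|Y\| = \sup_t \|Y_t\|_{C^8}$. Let $F_{s,t} = F^Y_{s,t}$ be the flow of $X + Y_t$ from time
$s$ to time $t \ge s$, and $\cL_{s,t} = \cL^Y_{s,t}$ its action on measures and densities.
When $Y = 0$ we write $\cL_t = \cL_{0,t}$, and similarly for other objects. Throughout,
$\|Y\|$ is small, and constants are independent of $Y$, $s$, $t$. Fix $b > 0$ such that the
derivatives of $F_{s,t}^{\pm1}$ of orders one to three are $O(e^{b(t-s)})$.

\subsection{Stable foliations and distortion}\label{sec:fol}

Sublevel sets of a Lyapunov function give arbitrarily small neighbourhoods of $\Lambda$ on
whose boundary $X$ points strictly inwards. We take two of them, an open $U$ and a compact
$K \subset U$. Both are forward invariant for small $Y$.

Given an invariant family of line fields $E_t$ on $U$, let $e_t$ be a local unit section and
$\bar v$ the component of a vector $v$ orthogonal to $E_t$. Put
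\[
  \lambda_{s,t} = |DF_{s,t} e_s|, \qquad
  A_{s,t} \colon E_s^\perp \to E_t^\perp, \ v \mapsto \overline{DF_{s,t} v}, \qquad
  J_{s,t} = |\det A_{s,t}| .
\]
These are cocycles, and $\det DF_{s,t} = \lambda_{s,t} J_{s,t}$. Integral curves of $E_t$ are
called \emph{leaves}. Along a leaf we use the arclength $\sigma$ and a parallel orthonormal
frame of $E_t^\perp$.

\begin{lem}\label{lem:fol}
If $U$ and $Y$ are small, there are line fields $E_t$ on $U$ with $DF_{s,t} E_s = E_t$ and the
following properties, with $a$ decreased if necessary.
\begin{enumerate}[label=(\roman*)]
\item They are bounded in $C^{1+\eta}$. As $\|Y\| \to 0$ they converge in $C^1$, uniformly in
$t$, to the line field $E$ of the unforced flow, which extends $E^s$.
\item $\lambda_{s,t} + J_{s,t}^{-1} + \lambda_{s,t} \|A_{s,t}\| \|A_{s,t}^{-1}\| \le C e^{-a(t-s)}$.
\item The leaves are uniformly $C^5$. The map induced by $F_{s,t}$ between leaves has derivatives
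of orders one to four bounded by $C \lambda_{s,t}$.
\item The matrix $B_t \colon v \mapsto \overline{De_t\, v}$ on $E_t^\perp$ is uniformly $C^2$ along
leaves. The normal variation field $n$ of any $C^1$ family of leaves, and $A = A_{s,t}$, satisfy
\begin{equation}\label{eq:ode}
  \partial_\sigma n = B_s n, \qquad
  \partial_\sigma A = \lambda_{s,t} (B_t \circ F_{s,t}) A - A B_s .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i)--(iii) are the invariant section and stable manifold theorems~\cite{HPS77} for a
sequence of maps; see~\cite{AM17} for the unforced flow. Indeed, fix a time at which the
quantities in assumption~\ref{a:hyp} are very small or very large, as appropriate. This persists
on $U$, for directions near $E^s$ and for small $Y$. Pull back a fixed smooth line field close to
$E^s$ by the successive maps. Up to lower order terms, each step contracts directions by
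$O(\lambda \|A^{-1}\|)$, the $C^{1+\eta}$ seminorm by $O(\lambda \|A^{-1}\| \|A\|^{1+\eta})$, and
the $j$-th derivative along integral curves by $O(\lambda^{1+j} \|A^{-1}\|)$. So the pullbacks
converge uniformly, with uniform bounds, to line fields depending continuously on $Y$.
Interpolation gives convergence in $C^1$. The last claim in (iii) follows by differentiating
$\log \lambda_{s,s+k} = \sum_{m<k} \log \lambda_{s+m,s+m+1} \circ F_{s,s+m}$.

The first equation in~\eqref{eq:ode} is the normal part of the variational equation of $e_s$.
The second holds because $An$ is the normal variation field of the image family. Write
$A_k = A_{s,s+k}$ and $A_{m+1} = a_m A_m$, so that
\[
  \Gamma_k := A_k^{-1} \partial_\sigma A_k
  = \sum_{m<k} A_{m+1}^{-1} (\partial_\sigma a_m) A_m .
\]
By (iii), the first three derivatives of $a_m$ are $O(\lambda_{s,s+m})$. Hence by (ii) the $m$-th
term is $O(e^{-am})$. Using $\partial_\sigma A_m = A_m \Gamma_m$ and
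$\partial_\sigma A_m^{-1} = -\Gamma_m A_m^{-1}$, we get the same bound for its first and then its
second derivative. Thus $\Gamma_k$ converges in $C^2$. By~\eqref{eq:ode} and (ii), the limit
is $-B_s$.
\end{proof}

Fix $\ell > 0$ much smaller than the distance from $K$ to $\partial U$ and than the radii of
curvature of the leaves. A \emph{stable arc} at time $s$ is an open arc $W$ in a leaf of $E_s$
which meets $K$ and has length at most $\ell$. By~\eqref{eq:ode}, for every $x \in W$,
\begin{equation}\label{eq:dist}
  \|A_{s,t}^{-1}\|_{C^2(W)} \le C \|A_{s,t}^{-1}(x)\|, \qquad
  \|J_{s,t}^{-1}\|_{C^2(W)} \le C J_{s,t}^{-1}(x) .
\end{equation}
For $y$ in a small flat disc almost orthogonal to $E_t$, let $H(y,\sigma)$ be the point at signed
distance $\sigma$ from $y$ along its leaf. Such \emph{charts} are bounded in $C^{1+\eta}$.
Moreover, $DH$ is bounded in $C^2$ as a function of $\sigma$: the normal part $n$ of
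$\partial_y H$ solves~\eqref{eq:ode}, and the tangential part has derivative
$n \cdot \partial_\sigma e_t$.

\subsection{Regularity across the leaves}

For the unforced flow put $w_n = J_n^{-1} \max\{1, \|A_n^{-1}\|\}^2$. A set is
\emph{$(n,c)$-separated} if any two of its points are more than $c$ apart after applying $F_k$,
for some integer $0 \le k \le n$. Note that $A_t \bX = \bX \circ F_t$.

\begin{lem}\label{lem:pressure}
There is $a' > 0$ such that for all $c, \kappa > 0$ and all $(n,c)$-separated $\mathcal E \subset K$,
\[
  \sum_{x \in \mathcal E} w_n(x) \le C_{c,\kappa}\, e^{\kappa n}, \qquad
  \sum_{x \in \mathcal E,\ |\bX(x)| \le e^{-an/4}} w_n(x) \le C_c\, e^{-a' n} .
\]
\end{lem}

\begin{proof}
The functions $\log w_n$ are continuous and subadditive. By the variational principle of Cao, Feng
and Huang~\cite{CFH08}, the exponential growth rate of the supremum of the first sum is at most
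\[
  \sup_\nu \Bigl( h_\nu(F_1) + \lim_{n\to\infty} \frac1n \int \log w_n \, d\nu \Bigr) ,
\]
where $\nu$ runs over the ergodic measures of $F_1$ on $K$. For $\nu = \delta_0$ the expression
equals $-(\beta_1 - \beta_2) + 2\beta_2 < 0$. Let $\nu \ne \delta_0$. If $\bX(x) = 0$ then
$X(F_t x) \to 0$, so $\bX \ne 0$ almost everywhere by recurrence. Therefore the Lyapunov exponents
of $A$ are $0$ and $\beta = \int \log J_1 \, d\nu > 0$. The limit equals $-\beta$, and
$h_\nu(F_1) \le \beta$ by Ruelle's inequality. This proves the first bound.

If $|\bX(x)| \le e^{-an/4}$, then $|X(F_t x)| = |DF_t X(x)| \le C e^{-at} + C e^{bt - an/4}$. The
origin is the only zero of $X$ in $K$ and is nondegenerate. Hence $|F_t x| \le C e^{-at}$ for
$t \le m := \lfloor an / (4a + 4b) \rfloor$, and consequently
$w_m(x) \le C e^{-(\beta_1 - 3\beta_2) m/2}$. Before time $m$, two such points can be
$c$-separated only during a bounded initial period. So they split into boundedly many classes,
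each of which $F_m$ maps to an $(n-m,c)$-separated set. Use $w_n \le w_m \cdot w_{n-m} \circ F_m$
and the first bound with a small $\kappa$.
\end{proof}

For $u$ supported in $K$ and $0 \le j \le k \le 2$, define at time $t$
\[
  |u|_{j,k} = \sup \Bigl| \int_W \varphi \, \partial^j u \, d\sigma \Bigr|, \qquad
  \|u\|_{j,k} = \sum_{i=0}^j |u|_{j-i,k-i} .
\]
The supremum is over stable arcs $W$ at time $t$, partial derivatives $\partial^j$ of order $j$,
and $\varphi \in C_c^k(W)$ with $\|\varphi\|_{C^k} \le 1$. The time will be clear from the context.
These seminorms decrease with $k$, and $\|u\|_{j,k} \le C \|u\|_{C^j}$. In a chart, for
compactly supported $\varphi$ and $k = 1,2$, the chain rule gives
\begin{equation}\label{eq:across}
  \Bigl| \partial_y \int u(H(y,\sigma)) \varphi(\sigma) \, d\sigma \Bigr|
  \le C |u|_{1,k} \|\varphi\|_{C^k} .
\end{equation}

\begin{lem}\label{lem:tame}
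For every $\kappa > 0$ there are $\delta, C > 0$ such that
$\|\cL_{s,t} u\|_{j,k} \le C e^{\kappa(t-s)} \|u\|_{j,k}$ whenever $\|Y\| \le \delta$.
\end{lem}

\begin{proof}
Let $N$ be a large integer and $F = F_{s,s+N}$, with the corresponding $\cL$, $A$, $J$. Constants
depending on $N$ are denoted by $C_N$. Take a stable arc $W$ at time $s+N$ and a test function
$\varphi$. Cover $F^{-1} W$ by consecutive arcs of length $\ell$, shifted by $\ell/2$ and truncated
at the ends, with a partition of unity $\theta_i$ bounded in $C^2$. Keep only the arcs $W_i$ which
meet $K$. They are stable arcs; choose $x_i \in W_i \cap K$. If $\partial^j$ differentiates along
the coordinate vectors $v_1, \dots, v_j$, then
\begin{equation}\label{eq:top}
  \int_W \varphi \, \partial^j \cL u \, d\sigma
  = \sum_i \int_{W_i} \frac{\theta_i \, \varphi \circ F}{J} \,
    D^j u \bigl[ A^{-1} \bar v_1, \dots, A^{-1} \bar v_j \bigr] \, d\sigma
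    + O \bigl( C_N \|u\|_{j-1,k-1} \bigr) ,
\end{equation}
with no error if $j = 0$. Indeed, $\cL u \circ F = u / (\lambda J)$, so up to terms with fewer
derivatives of $u$ we get this formula with $DF^{-1} v_l$ in place of $A^{-1} \bar v_l$. The
difference of these vectors is tangent to $W_i$, and we integrate the tangential derivatives by
parts. By~\eqref{eq:dist}, the $i$-th integral is at most
$C J(x_i)^{-1} \|A^{-1}(x_i)\|^j |u|_{j,k}$.

Let $i \ne i'$ be congruent modulo $4$. The arc of $F^{-1}W$ from $x_i$ to $x_{i'}$ has length at
least $\ell$, and after time $N$ it has length at most $\ell$. At the first integer time when its
length is at most $\ell$, it lies in a leaf and has length comparable to $\ell$. Its endpoints are
then at least $2c$ apart, with $c$ independent of $N$ and $Y$. So if $\|Y\|$ is small in terms of
$N$, the points $x_i$ form four $(N,c)$-separated sets for the unforced flow, and
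$J^{-1} \|A^{-1}\|^j \le 2 w_N$. By Lemma~\ref{lem:pressure}, for large $N$,
\[
  |\cL u|_{j,k} \le e^{\kappa N/2} |u|_{j,k} + C_N \|u\|_{j-1,k-1} .
\]
The same computation gives a bound $C_N$ for times shorter than $N$. Iterating this triangular
system of inequalities, we obtain the growth bound $C (1 + t - s)^2 e^{\kappa (t-s)/2}$.
\end{proof}

\begin{lem}\label{lem:bounded}
Let $Y = 0$. Then $\sup_t |\cL_t 1_K|_{0,0} < \infty$, and $\sup_t \|\cL_t \rho\|_{1,1} < \infty$
for every smooth $\rho$ supported in $K$. Moreover, $\Lambda$ contains no stable arc.
\end{lem}

\begin{proof}
We improve the estimate of~\eqref{eq:top} for $j = k = 1$. By Lemma~\ref{lem:pressure}, the arcs
with $|\bX(x_i)| \le e^{-aN/4}$ contribute at most $C e^{-a'N} |u|_{1,1}$. On any other arc write
$A^{-1} \bar v = \zeta \bX + r$ with $r \perp \bX$. Then
\[
  |r| = \frac{|\det(\bX \circ F_N, \bar v)|}{J \, |\bX|} .
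\]
The flow permutes the leaves, so $\bX$ solves the first equation in~\eqref{eq:ode}. Hence
$\|r\|_{C^1} \le C e^{-3aN/4}$ and $\|\zeta\|_{C^1} \le C_N$. Since $X - \bX$ is tangent to the leaf,
another integration by parts and Lemma~\ref{lem:pressure} give, for large $N$,
\[
  |\cL_N u|_{1,1} \le \tfrac12 |u|_{1,1} + C \bigl( |u|_{0,0} + |X \cdot \nabla u|_{0,0} \bigr) .
\]
For $u = \cL_t \rho$ we have $\dv(Xu) = \cL_t \dv(X\rho)$, and so
$|u| + |X \cdot \nabla u| \le C_\rho \cL_t 1_K$. Therefore
\[
  \|\cL_t \rho\|_{1,1} \le C_\rho \Theta(t), \quad \text{where} \quad
  \Theta(t) = \sup_{s \le t} |\cL_s 1_K|_{0,0} .
\]
For $u \ge 0$ and small $\epsilon > 0$, averaging~\eqref{eq:across} over a disc of radius $\epsilon$
gives $|u|_{0,0} \le C \epsilon |u|_{1,1} + C \epsilon^{-2} \|u\|_{L^1}$. Apply this to
$\cL_t \rho$ with a smooth $\rho \ge \cL_1 1_K$ supported in $K$. For a suitable $\epsilon$ we get
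$\Theta(t+1) \le \frac12 \Theta(t) + C$, so $\Theta$ is bounded.

Finally, $\cL_t 1_K \to \infty$ uniformly on $\Lambda$ because $\dv X < 0$. So $\Lambda$ cannot
contain a stable arc.
\end{proof}

\subsection{The quotient and virtual expansion}

We now collapse the stable leaves, in the spirit of Williams~\cite{W79}. By
Lemma~\ref{lem:bounded}, every point of $\Lambda$ lies on a short stable arc with endpoints outside
$\Lambda$. Hence $\Lambda$ is covered by finitely many \emph{boxes} $H_j(D_j \times I_j)$, where
$D_j$ is an open disc and $I_j \ni 0$ an open interval, whose closures lie in the interior of $K$
and whose lids $H_j(\overline{D_j} \times \partial I_j)$ miss $\Lambda$. The arcs
$H_j(\{y\} \times I_j)$ are the \emph{fibres}, and $\pi_j$ is the projection to $D_j$ along them.

Choose nonnegative $\zeta_j \in C_c^\infty(D_j)$, $c_j \in C_c^\infty(I_j)$ and a compact
neighbourhood $K' \subset K$ of $\Lambda$ with two properties: the functions
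$\tilde\chi_j = \zeta_j(y) c_j(\sigma)$ have a positive sum on $K'$, and $K'$ misses the closure of
each $H_j(D_j \times \{c_j \ne 1\})$. Multiplying the $\tilde\chi_j$ by a smooth function of their
sum, we get a partition of unity $\chi_j$ on $K'$. For small $Y$ the same $D_j, I_j, \zeta_j, c_j, K'$
work with the charts of $E_t$, giving $\pi_{j,t}$ and $\chi_{j,t}$. Fix an integer $T$ such that
$F_{s,t} K \subset K'$ for $t - s \ge T$.

Regard $D = \bigsqcup_j D_j$ as a subset of $\R^2$, and let $D' = \bigsqcup_j \supp \zeta_j$. Define
\[
  \Pi_t u = \sum_j (\pi_{j,t})_* (\chi_{j,t} u), \qquad
  P_{s,t} f = \Pi_t \cL_{s,t} f \quad (t - s \ge T) ,
\]
where a density $f$ on $D$ is viewed as a measure on $\R^3$ carried by the discs.

The image of a fibre under $F_{s,t}$ is a piece of a leaf inside $K'$. If it meets a box, it stays
in one fibre, in the part where $c_j = 1$. So all $\chi_{j,t}$ and $\pi_{j,t}$ are constant on it,
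and $\Pi_t \cL_{s,t} \delta_x$ is constant as $x$ runs over a fibre. It follows that
\begin{equation}\label{eq:semi}
  \Pi_t \cL_{s,t} = P_{s,t} \Pi_s \ \text{ on measures on } K', \qquad
  P_{s,t} P_{r,s} = P_{r,t} .
\end{equation}
On $D_j$ we have $\Pi_t u(y) = \int (\chi_{j,t} u)(H_j) |\det DH_j| \, d\sigma$. The factor
multiplying $u$ is bounded in $C^2$ in $\sigma$ and is $\eta$-H\"older in $y$. By interpolation it
is $\eta/2$-H\"older in $y$ with values in $C^1$. Together with~\eqref{eq:across} this gives
\begin{equation}\label{eq:holder}
  \|\Pi_t u\|_\infty \le C |u|_{0,1}, \qquad \|\Pi_t u\|_{C^{\eta/2}} \le C \|u\|_{1,2} .
\end{equation}

In the rest of this subsection $Y = 0$ and $P = P_{0,T}$.

\begin{lem}\label{lem:rpf}
The measure $\Pi \mu$ has a continuous density $h$, and $Ph = h$. For $f \in C_c(D)$ we have
$P^n f \to h \int f$ uniformly. For smooth probability densities $\rho$ supported in $K$ we have
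$\cL_t \rho \to \mu$ weakly.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:bounded} and~\eqref{eq:holder}, the functions $\Pi \cL_t \rho$ are bounded and
equicontinuous. By assumption~\ref{a:mix} their time averages converge to $\Pi\mu$. So $h$ exists,
and $Ph = h$ by~\eqref{eq:semi}.

Given $\epsilon > 0$, there is thus $t \ge T$ such that $\Pi \cL_t \rho$ has mass less than
$\epsilon$ on $\{h = 0\}$. Then $\|\Pi \cL_t \rho - vh\|_{L^1} \le 2\epsilon$ for some bounded $v$.
Put $\tilde v = \sum_j \chi_j \, v \circ \pi_j$. Since fibres are contracted, for continuous $\psi$
and $s \to \infty$,
\[
  \langle \cL_{t+s} \rho, \psi \rangle
  = \langle vh, \psi \circ F_s \rangle + O(\epsilon) + o(1)
  = \int \tilde v \, \psi \circ F_s \, d\mu + O(\epsilon) + o(1) .
\]
As $\mu$ is mixing and $\mu(\tilde v) = 1 + O(\epsilon)$, we get $\cL_t \rho \to \mu$. By
equicontinuity, $\Pi \cL_t \rho \to h$ uniformly. By linearity and the boundedness of
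$\Pi \cL_t 1_K$, we have $\Pi \cL_t \rho \to h \int \rho$ for all continuous $\rho$ supported in
the boxes. Finally, spreading $f$ along the fibres gives such a $\rho$ with
$P^n f = \Pi \cL_{nT} \rho$.
\end{proof}

Write $y' \to y$ if $y \in D_j$, $\chi_j(F_T y') > 0$ and $\pi_j F_T y' = y$. A \emph{path} is a
sequence $y_{-n} \to \dots \to y_0$. If $y_0 \in D_j$, the composition of its steps is
$\pi_j F_{nT}$ near $y_{-n}$. Denote the derivative by $G_n \colon T_{y_{-n}} D \to T_{y_0} D$. Then
$|\det G_n|$ is comparable to $J_{nT}(y_{-n})$. The \emph{$f$-weight} of a path is
$f(y_{-n}) / |\det G_n|$ times the product of the numbers $\chi_j(F_T y')$ over its steps. Thus
$P^n f(y)$ is the total $f$-weight of the paths of length $n$ ending at $y$. For given endpoints,
the products add up to $\chi_j(F_{nT} y_{-n}) \le 1$. Fix $f_0 \in C_c^\infty(D)$ with
$1_{D'} \le f_0 \le 1$.

The starting points in one disc $D_i$ of the paths of length $n$ ending at $y$ are
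$(nT,c)$-separated, for a small fixed $c$. Indeed, the chord between two of them is transverse to
$E$. By domination it stays uniformly transverse as long as the two orbits are $c$-close. But at
time $nT$ the two points lie on one fibre.

Call a path \emph{$m$-good} if $|\bX(y_{-k})| > e^{-akT/4}$ for $m \le k \le n$. Applying
Lemma~\ref{lem:pressure} for each $k$ and using $\sup_n \|P^n f\|_\infty < \infty$, we find for
$f \in \{f_0, h\}$, uniformly in $y$ and $n \ge m$,
\begin{equation}\label{eq:bad}
  \text{the paths ending at $y$ which are not $m$-good have $f$-weight } O(e^{-a'm}) .
\end{equation}
In particular $\bX \ne 0$ on the open set $\Omega = \{h > 0\}$. A path starting in $\Omega$ stays in
$\Omega$, because $Ph = h$. For $y \in \Omega$, the $h$-weights divided by $h(y)$ define the law
$\PP_y$ of a Markov chain $y_0 = y, y_{-1}, y_{-2}, \dots$ in $\Omega$.

Let $\hX = D\pi_j X$ on $D_j$. Its length is comparable to $|\bX|$, and
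$G_n \hX(y_{-n}) = \hX(y_0)$. Where $\hX \ne 0$, consider the orthogonal covectors
$\omega^0 = \langle \hX, \cdot \rangle / |\hX|^2$ and $\omega^1 = \det(\hX, \cdot)$. Along a path,
\begin{equation}\label{eq:tau}
  G_n^* \omega^1 = (\det G_n) \, \omega^1, \qquad G_n^* (\omega^0 + \tau_n \omega^1) = \omega^0
\end{equation}
for a unique number $\tau_n$, and $|\tau_1| \le C |\hX(y_0)|^{-2}$. If $\tau'$ is the number attached
to $y_{-n} \to \dots \to y_{-m}$, then
\begin{equation}\label{eq:affine}
  \tau_n = \tau_m + \tau' / \det G_m .
\end{equation}
Summing the one-step increments and using $|\det G_k| \ge C^{-1} e^{akT}$, we get
\begin{equation}\label{eq:cauchy}
  |\tau_n - \tau_m| \le C e^{-amT/2} \quad \text{on $m$-good paths.}
\end{equation}
By~\eqref{eq:bad}, the limit $\tau = \lim \tau_n$ exists $\PP_y$-almost surely, and the convergence
in probability is locally uniform in $y \in \Omega$. Hence the law of $\tau$ under $\PP_y$ is weakly
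continuous in $y$.

\begin{lem}\label{lem:atoms}
For every $y \in \Omega$, the law of $\tau$ under $\PP_y$ has no atoms.
\end{lem}

\begin{proof}
Let $\mathfrak a(y)$ be the mass of the largest atom; it is upper semicontinuous.
By~\eqref{eq:affine} and the Markov property, for every $\tau_* \in \R$,
\begin{equation}\label{eq:levy}
  \PP_y(\tau = \tau_* \mid y_{-1}, \dots, y_{-m}) \le \mathfrak a(y_{-m}) .
\end{equation}
By Lemma~\ref{lem:rpf}, the law of $y_{-m}$ tends to $h \, dy$. Taking expectations, we get
$\mathfrak a(y) \le \int \mathfrak a h$ for all $y \in \Omega$. So equality holds almost everywhere,
and then everywhere by semicontinuity. Suppose that the constant $\mathfrak a$ is positive. If
$\tau_*$ is an atom, the left side of~\eqref{eq:levy} tends to $1$ with positive probability, by
martingale convergence. Thus $\mathfrak a = 1$, and $\tau$ is a continuous function of $y_0$ alone.
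By~\eqref{eq:tau} and~\eqref{eq:affine}, $\omega = \omega^0 + \tau \omega^1$ is then a continuous
$1$-form on $\Omega$ with $\omega(\hX) = 1$ and $G_n^* \omega = \omega$ along all paths in $\Omega$.

The union of the fibres over $\Omega$ is open. By assumption~\ref{a:dense}, $\Omega$ contains a point
$y_* \in W^s(0)$. It also contains a point $y'$ such that, for large $n$, $F_{nT} y'$ is joined to
some $z \in W^u(0) \setminus \{0\}$ by a piece of a leaf in $K'$. Choose $j$ with $\chi_j(z) > 0$.
Then $\pi_j z = \pi_j F_{nT} y' \in \Omega$. Let $\Sigma = \{F_t z : 0 \le t \le t_1\}$, with
$t_1 > 0$ so small that $\chi_j > 0$ on $\Sigma$ and $\pi_j \Sigma \subset \Omega$.

Take a curve in $\Omega$ crossing $W^s(0)$ transversally at $y_*$. By the inclination lemma, it has
subarcs $\Sigma_n$ shrinking to $y_*$ such that $F_{nT} \Sigma_n \to \Sigma$ in $C^1$. Then
\[
  0 = \lim_{n} \int_{\Sigma_n} \omega
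  = \lim_{n} \int_{\pi_j F_{nT} \Sigma_n} \omega
  = \int_{\pi_j \Sigma} \omega = t_1 ,
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:virtual}
There are $n \ge 1$ and $\alpha \in (0,\eta/2)$ such that for all $y \in D$ and unit covectors $\xi$
at $y$, the sum of $(f_0\text{-weight}) \cdot |G_n^* \xi|^{-2\alpha}$ over the paths of length $n$
ending at $y$ is at most $1/256$.
\end{prop}

\begin{proof}
Let $\epsilon_n$ be the supremum over $(y,\xi)$ of the $f_0$-weight of the paths with
$|G_n^* \xi| \le e^{anT/2}$. We claim that $\epsilon_n \to 0$. By compactness it is enough to follow
a sequence $(y^n, \xi^n) \to (y,\xi)$ with $y \in D'$. If $h(y) = 0$, then even the total weight
$P^n f_0(y^n)$ tends to zero.

Let $y \in \Omega$, and write $\xi^n = \xi^n_0 \omega^0 + \xi^n_1 \omega^1$. On an $m$-good path,
\eqref{eq:tau} gives
\[
  |G_n^* \xi^n| \ge |\xi_1^n - \xi_0^n \tau_n| \, |\det G_n| \, |\hX(y_{-n})|
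  \ge C^{-1} |\xi_1^n - \xi_0^n \tau_n| \, e^{3anT/4} .
\]
By~\eqref{eq:cauchy}, an $m$-good path with $|G_n^* \xi^n| \le e^{anT/2}$ and $n \ge 2m$ therefore
satisfies $|\xi_1^n - \xi_0^n \tau_m| \le C e^{-amT/2}$. This involves only the last $m$ steps, and
$P^{n-m} f_0 \to h \int f_0$ uniformly. With~\eqref{eq:bad}, the upper limit of the weights in
question is at most
\[
  C \, \PP_y \bigl( |\xi_1 - \xi_0 \tau_m| \le C e^{-amT/2} \bigr) + C e^{-a'm} .
\]
This tends to zero as $m \to \infty$ by Lemma~\ref{lem:atoms}, and the claim follows.

Since $\|G_n^{-1}\| \le C e^{bnT}$, the sum in the statement is at most
$C e^{-\alpha a nT} + C \epsilon_n e^{2 \alpha b nT}$ for $\alpha \le 1$. Take $\alpha = L / (nT)$,
with first $L$ and then $n$ large.
\end{proof}

\subsection{Memory loss and response}

We return to small forcings. Let $n$, $\alpha$ be as in Proposition~\ref{prop:virtual}, put $N = nT$,
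and let
\[
  [f]^2 = \iint_{\R^2 \times \R^2} \frac{|f(y) - f(y')|^2}{|y - y'|^{2 + 2\alpha}} \, dy \, dy'
  = c_\alpha \int |\xi|^{2\alpha} |\hat f(\xi)|^2 \, d\xi .
\]
The next lemma is Tsujii's inequality~\cite{Ts22}. Our maps are only $C^{1+\eta}$, so we give a proof
without pseudodifferential calculus.

\begin{lem}\label{lem:LY}
If $f$ is supported in $D'$, then $[P_{s,s+N} f] \le \frac12 [f] + C \|f\|_{L^2}$.
\end{lem}

\begin{proof}
Using a fixed fine partition of $f_0$, write $P_{s,s+N} f = \sum_i (g_i)_* (p_i f)$. The sum is finite,
the $p_i \ge 0$ are Lipschitz with $\sum_i p_i \le 1$, and $g_i$ is a restriction of some
$\pi_{j,s+N} F_{s,s+N}$ which is a diffeomorphism on a fixed neighbourhood of $\supp p_i$. By
Lemma~\ref{lem:fol}(i), the $g_i$ are bounded in $C^{1+\eta}$, and $g_i$, $Dg_i$, $p_i$ converge
uniformly as $\|Y\| \to 0$. So for small $Y$ and $|\xi| = 1$, Proposition~\ref{prop:virtual} gives
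\[
  \sum_i \frac{p_i}{|\det Dg_i| \, |Dg_i^* \xi|^{2\alpha}} (g_i^{-1} y) \le \frac1{128} .
\]

Write $\lesssim$ for inequality up to an additive term $C \|f\|_{L^2}^2$. If $\theta = (\theta_k)$ is
an $\eta$-H\"older map into the unit ball of $\ell^2$, the double integral shows that
\begin{equation}\label{eq:local}
  \sum_k [\theta_k f]^2 \lesssim 2 [f]^2, \qquad \text{and} \qquad
  [f]^2 \lesssim 2 \sum_k [\theta_k f]^2 \quad \text{if } \sum_k \theta_k^2 = 1 .
\end{equation}
Choose smooth $\theta_k$ with $\sum_k \theta_k^2 = 1$, supported in balls of a small radius with
centres $y_k$. For each $k$, consider only those $i$ for which $g_i(\supp p_i)$ meets the ball. Put
$G_{ik} = Dg_i(g_i^{-1} y_k)$, and let $p_{ik}$ be slightly larger than the supremum of
$p_i \circ g_i^{-1}$ on the ball. For a small enough radius,
\[
  \sum_i \frac{p_{ik} |\xi|^{2\alpha}}{|\det G_{ik}| \, |G_{ik}^* \xi|^{2\alpha}} \le \frac1{64}
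  \qquad (\xi \ne 0) .
\]
Let $u_{ik} = \theta_k \cdot (g_i)_*(p_i f)$ and $v_{ik} = (G_{ik}^{-1})_* u_{ik}$, so that
$\hat u_{ik}(\xi) = \hat v_{ik}(G_{ik}^* \xi)$. By the Cauchy--Schwarz inequality,
\[
  |\xi|^{2\alpha} \Bigl| \sum_i \hat u_{ik}(\xi) \Bigr|^2
  \le \frac1{64} \sum_i \frac{|\det G_{ik}|}{p_{ik}} \,
  |G_{ik}^* \xi|^{2\alpha} \, |\hat v_{ik}(G_{ik}^* \xi)|^2 .
\]
Integration gives $[\theta_k P_{s,s+N} f]^2 \le \frac1{64} \sum_i p_{ik}^{-1} [v_{ik}]^2$.

Now $v_{ik}$ is the pushforward of $(\theta_k \circ g_i) p_i f$ by $G_{ik}^{-1} g_i$. Near the support,
the derivative of this map is H\"older and close to the identity. A change of variables in the double
integral and~\eqref{eq:local} give $[v_{ik}]^2 \lesssim 4 [(\theta_k \circ g_i) p_i f]^2$. Finally,
$\sum_{i,k} (\theta_k \circ g_i)^2 p_i^2 / p_{ik} \le 1$. Using both parts of~\eqref{eq:local},
\[
  [P_{s,s+N} f]^2 \lesssim 2 \cdot \tfrac1{64} \cdot 4 \cdot 2 \, [f]^2 = \tfrac14 [f]^2 . \qedhere
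\]
\end{proof}

\begin{prop}\label{prop:memory}
There are $\delta_0, \gamma_0, C > 0$ such that for $\|Y\| \le \delta_0$ and $u \in C^1$ supported in
$K$ with $\int u = 0$,
\[
  |\langle \cL_{s,t} u, \psi \rangle| \le C e^{-\gamma_0 (t-s)} \|u\|_{1,2} \|\psi\|_{C^1} .
\]
\end{prop}

\begin{proof}
We first work in the quotient, with a perturbation argument of the kind used in~\cite{KL99}. For $f$
supported in $D'$ let $\|f\|_* = [f] + \|f\|_{L^1}$. The operators $P_{s,t}$ are $L^1$ contractions,
and $\|f\|_{L^2} \le \epsilon [f] + C_\epsilon \|f\|_{L^1}$. So Lemma~\ref{lem:LY} gives
$\|P_{s,s+mN} f\|_* \le (3/4)^m \|f\|_* + C \|f\|_{L^1}$, and hence
\[
  \|P_{s,s+2mN} f\|_* \le C (3/4)^m \|f\|_* + C \|P_{s,s+mN} f\|_{L^1} .
\]
The set $\{\|f\|_* \le 1,\ \int f = 0\}$ is compact in $L^1$. For $Y = 0$, Lemma~\ref{lem:rpf} gives
$m$ such that the right side is at most $1/4$ on this set. As $\|Y\| \to 0$, the operators
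$P_{s,s+mN}$ converge strongly in $L^1(D')$, uniformly in $s$. So the right side is at most $1/2$ for
small $Y$. Iterating and using~\eqref{eq:semi}, \eqref{eq:holder} and Lemma~\ref{lem:tame}, we find
$\gamma_1 > 0$ such that for $r = s + kN$ with $k \ge 1$,
\[
  \|\Pi_r \cL_{s,r} u\|_{L^1} \le C e^{-\gamma_1 (r-s)} \|u\|_{1,2} .
\]

For $t - s \le 4N$ the proposition follows by integrating along leaves in finitely many charts.
Otherwise take such an $r$ within $N$ of $(s+t)/2$, and let $\Psi = \psi \circ F_{r,t}$. Then
\[
  \langle \cL_{s,t} u, \psi \rangle = \langle \Pi_r \cL_{s,r} u, \Psi \rangle
  + \sum_j \bigl\langle \cL_{s,r} u, \, \chi_{j,r} (\Psi - \Psi \circ \pi_{j,r}) \bigr\rangle .
\]
The first term has just been estimated. Along each fibre, $\Psi - \Psi \circ \pi_{j,r}$ has $C^1$ norm
at most $C e^{-a(t-r)} \|\psi\|_{C^1}$. So the sum is at most
$C e^{-a(t-r)} \|\psi\|_{C^1} |\cL_{s,r} u|_{0,1}$, and we apply Lemma~\ref{lem:tame} with
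$\kappa = a/2$.
\end{proof}

\begin{prop}\label{prop:response}
Let $\gamma = \gamma_0/2$. There are $\delta_1, C > 0$ such that for $\|Y\| \le \delta_1$,
$r \le s \le t$, every $\rho \in C^2$ supported in $K$ and every vector field $Z$,
\[
  \bigl| \langle \cL_{r,s} \rho, \, Z \cdot \nabla (\psi \circ F_{s,t}) \rangle \bigr|
  \le C e^{-\gamma (t-s)} \|\rho\|_{C^2} \|Z\|_{C^8} \|\psi\|_{C^2} .
\]
\end{prop}

\begin{proof}
Normalize the three norms to $1$. Let $L = 1 + b/\gamma_0$ and $\kappa = \gamma_0 / (2L)$, and take
$\delta_1 \le \delta_0$ as in Lemma~\ref{lem:tame}. With $s_k = \max\{s - k, r\}$, write
\[
  \cL_{r,s} \rho = \sum_{k \ge 0} v_k, \qquad v_0 = \rho, \qquad
  v_{k+1} = \cL_{s_k,s} (\cL_{s_{k+1},s_k} \rho - \rho) .
\]
We estimate $I_k = \langle v_k, Z \cdot \nabla (\psi \circ F_{s,t}) \rangle$ in two ways.
Proposition~\ref{prop:memory}, applied before time $s$, gives
$|I_k| \le C e^{-\gamma_0 k + b(t-s)}$. On the other hand,
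$I_k = -\langle \cL_{s,t} \dv(Z v_k), \psi \rangle$ and
\[
  \|\dv(Z v_k)\|_{1,2} \le C \|v_k\|_{2,2} \le C e^{\kappa k} .
\]
So Proposition~\ref{prop:memory}, applied after time $s$, gives
$|I_k| \le C e^{\kappa k - \gamma_0 (t-s)}$. Sum the second bound over $k \le L(t-s)$ and the first
over the remaining $k$.
\end{proof}

\subsection{The self-consistent equation}

Let $\|Y\|, \|Y'\| \le \delta_1$, and fix a smooth probability density $\rho$ supported in $K$.
Differentiating $\langle \cL^Y_{r,s} \rho, \psi \circ F^{Y'}_{s,t} \rangle$ in $s$, we obtain
\begin{equation}\label{eq:duhamel}
  \langle \cL^Y_{r,t} \rho - \cL^{Y'}_{r,t} \rho, \psi \rangle
  = \int_r^t \bigl\langle \cL^Y_{r,s} \rho, \,
    (Y_s - Y'_s) \cdot \nabla (\psi \circ F^{Y'}_{s,t}) \bigr\rangle \, ds .
\end{equation}
Proposition~\ref{prop:response} applies to the forcing equal to $Y$ before time $s$ and to $Y'$
afterwards. Hence
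\begin{equation}\label{eq:lip}
  d(\cL^Y_{r,t} \rho, \cL^{Y'}_{r,t} \rho)
  \le C \int_r^t e^{-\gamma(t-s)} \|Y_s - Y'_s\|_{C^8} \, ds .
\end{equation}
Proposition~\ref{prop:memory} with $u = \cL_1 \rho - \rho$ and Lemma~\ref{lem:rpf} give
$d(\cL_t \rho, \mu) \le C e^{-\gamma t}$. Therefore
\begin{equation}\label{eq:near}
  d(\cL^Y_{r,t} \rho, \mu)
  \le C e^{-\gamma(t-r)} + C \int_r^t e^{-\gamma(t-s)} \|Y_s\|_{C^8} \, ds .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We reduce the problem to a convolution inequality, as is done for maps in~\cite{BK24}. Let $\nu_t$,
$\nu'_t$ be solutions with absolutely continuous initial states on $K$. The forcings
$Y_t = \eps V[\nu_t]$ and $Y'_t = \eps V[\nu'_t]$ are small, and
$\|Y_t - Y'_t\|_{C^8} \le C |\eps| \, d(\nu_t, \nu'_t)$. By~\eqref{eq:lip},
\[
  d(\nu_t, \nu'_t) \le g(t) + C_1 |\eps| \int_0^t e^{-\gamma(t-s)} d(\nu_s, \nu'_s) \, ds ,
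\]
where $g(t) = d(\cL^Y_{0,t} \nu_0, \cL^Y_{0,t} \rho) + d(\cL^{Y'}_{0,t} \nu'_0, \cL^{Y'}_{0,t} \rho)$.
The constant $C_1$ depends on $\rho$ but not on the initial states. Let $C_1 |\eps| \le \gamma/4$.

Approximating the initial densities in $L^1$ by smooth ones and using
Proposition~\ref{prop:memory}, we see that $g(t) \to 0$. So $\limsup d(\nu_t,\nu'_t)$ is at most a
quarter of itself, and vanishes. For $C^1$ initial densities, $g(t) = O(e^{-\gamma t})$. Taking the
supremum of $e^{\gamma t/2} d(\nu_t,\nu'_t)$ over bounded intervals, we get
$d(\nu_t,\nu'_t) = O(e^{-\gamma t/2})$, with a constant proportional to the sum of the $C^1$ norms.

Apply the last bound with $\nu'_t = \nu_{t+s}$, $s \in [0,1]$. It shows that a solution with a $C^1$
initial density converges at the stated rate to some $\mu_\eps$. The limit is stationary by continuous
dependence on the initial state. By the previous paragraph, it attracts all absolutely continuous
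states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Proposition~\ref{prop:response} with $Y = 0$ and $r \to -\infty$ gives $|R(t)| \le C e^{-\gamma t}$.
So $\Delta$ has finitely many zeros with $\operatorname{Re} z \ge -\gamma/2$. We use the Paley--Wiener
theorem~\cite[Chapter~2]{GLS90} in this form: if $c \le \gamma/2$ and $\Delta \ne 0$ on
$\operatorname{Re} z \ge -c$, then a solution of $m = g + R * m$ on $[0,t]$ satisfies
\begin{equation}\label{eq:PW}
  \sup_{s \le t} e^{cs} |m(s)| \le C_c \sup_{s \le t} e^{cs} |g(s)| .
\end{equation}

Let $\nu_s = \cL^Y_{r,s} \rho$ with $\|Y\| \le \delta_1$, and put
$R_{ij}(t,s) = \int Z_j \cdot \nabla (q_i \circ F_{t-s}) \, d\nu_s$. The difference $R(t,s) - R(t-s)$
is $O(e^{-\gamma(t-s)})$ by Proposition~\ref{prop:response}, and $O(e^{b(t-s)} d(\nu_s,\mu))$ by the
definition of $d$. So for some $\vartheta > 0$,
\begin{equation}\label{eq:R}
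  |R(t,s) - R(t-s)| \le C e^{-\gamma(t-s)/2} d(\nu_s,\mu)^\vartheta .
\end{equation}
For $t \ge 0$ the forcing is $Y_t = \sum_j m_j(t) Z_j$, where $m(t) = \nu_t(q) - \mu(q)$.

(a) Let $r \le -1/\delta$ and $\|Y_s\|_{C^8} \le \delta$ for $s < 0$. Fix a small $\delta_2$, take
$\delta \ll \delta_2$, and work on the maximal interval where $|m| \le \delta_2$. There
$d(\nu_s,\mu) \le C \delta_2$ by~\eqref{eq:near}. Use~\eqref{eq:duhamel} with $Y'$ equal to $Y$
switched off at time $0$, and~\eqref{eq:near} for $Y'$:
\[
  m(t) = O(\delta e^{-\gamma t}) + \int_0^t R(t,s) m(s) \, ds .
\]
Choose $c \in (0,\gamma/2)$ such that $\Delta \ne 0$ on $\operatorname{Re} z \ge -c$.
By~\eqref{eq:PW} and~\eqref{eq:R},
\[
  \sup_{s \le t} e^{cs} |m(s)| \le C \delta + C \delta_2^\vartheta \sup_{s \le t} e^{cs} |m(s)| .
\]
For small $\delta_2$ we get $|m(t)| \le C \delta e^{-ct} < \delta_2$. So the interval is $[0,\infty)$,
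and~\eqref{eq:near} completes the proof.

(b) Let $z$ be a zero of $\Delta$ with the largest real part $\beta > 0$. Let $w$ be a unit vector,
real if $z$ is real, with $\int_0^\infty e^{-zt} R(t) w \, dt = w$. Then
$m^\circ(t) = \delta \operatorname{Re}(e^{zt} w)$ satisfies
$m^\circ(t) = \int_{-\infty}^t R(t-s) m^\circ(s) \, ds$. For $s < 0$ put $m(s) = m^\circ(s)$ and
$Y_s = \sum_j m_j(s) Z_j$. At first take $r = -\infty$. The limit defining $\nu_s$ exists by
Proposition~\ref{prop:memory}, and~\eqref{eq:duhamel}, \eqref{eq:near}, \eqref{eq:R} pass to the
limit. Thus
\[
  m(t) = \int_{-\infty}^t R(t,s) m(s) \, ds \qquad (t \ge 0) .
\]
As long as $|m(s)| \le 2 \delta e^{\beta s} \le \delta_2$ for all $s \le t$, we have
$d(\nu_s,\mu) \le C \delta e^{\beta s}$ by~\eqref{eq:near}. By~\eqref{eq:R}, $m - m^\circ$ then solves
the equation $m - m^\circ = g + R * (m - m^\circ)$ with $|g(t)| \le C (\delta e^{\beta t})^{1+\vartheta}$.
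Now~\eqref{eq:PW} with $c = -(1+\vartheta)\beta$ gives
\[
  |m(t) - m^\circ(t)| \le C (\delta e^{\beta t})^{1+\vartheta} .
\]
By continuity this persists until $\delta e^{\beta t}$ reaches a small constant $c_1$ independent of
$\delta$. Within a bounded time before that moment there is $t$ with
$|m^\circ(t)| \ge \frac12 \delta e^{\beta t}$. If $c_1$ is small, then $|m(t)|$, and with it
$d(\nu_t,\mu)$, is bounded below independently of $\delta$. By continuous dependence on $\nu_0$, half
of this lower bound holds for all sufficiently negative finite $r$. For such $r$, the state $\nu_0$ is
a $C\delta$-perturbation of $\mu$, and $\delta$ is arbitrarily small.
\end{proof}

\section{Example: the classical Lorenz equations}\label{sec:example}

\begin{prop}
The vector field~\eqref{eq:lorenz} satisfies assumptions~\ref{a:hyp}--\ref{a:dense}.
\end{prop}

\begin{proof}
Tucker~\cite{T02} proved that $\Lambda$ is a robustly transitive attractor, and its only equilibrium is
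the origin. By Morales, Pacifico and Pujals~\cite{MPP04}, it is singular hyperbolic: there is a
dominated splitting with $E^s$ contracted and area in $E^{cu}$ expanded. The divergence is $-41/3$, and
\[
  \beta_1 = \frac{\sqrt{1201} - 11}{2} \approx 11.83, \qquad \beta_2 = \frac83, \qquad
  \beta_3 = \frac{\sqrt{1201} + 11}{2} \approx 22.83 .
\]
This gives~\ref{a:eq}, and all of~\ref{a:hyp} except~\eqref{eq:bunch}.

The bunching~\eqref{eq:bunch} is due to Ara\'ujo and Melbourne~\cite{AM17}. We recall why it holds. The
logarithm of its left side is continuous and subadditive, so by~\cite{S98} it is enough that its growth
rate be negative for every ergodic measure. For $\delta_0$ the rate is
$-\beta_3 + \beta_2 + (1+\eta)\beta_1$. Any other ergodic measure has exponents $-41/3 - \beta$, $0$,
$\beta$ with $0 < \beta \le \max_\Lambda \|DX\|$, and the rate is $-41/3 + \eta\beta$. Both are negative
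for small $\eta$.

By~\cite{APPV09}, time averages converge to $\mu$ almost everywhere in $\cB$, and $\mu$ is mixing
by~\cite[Theorem~1]{LMP05}. This is~\ref{a:mix}.

For~\ref{a:dense} we use Tucker's description of the return map, as stated in~\cite[Section~2]{LMP05}.
Its quotient by the stable foliation of the cross-section is a map $f$ of $[-1,1]$ with two increasing
branches, and the leaf $0$ lies in $W^s(0)$. Further, $f(0^\pm) = \mp 1$, $f(1) \in (0,1)$,
$f(-1) \in (-1,0)$, and every open interval has an iterate which contains $(0,1)$. The next iterate then
contains both $0$ and $f(-1)$. The leaf $f(-1)$ contains the second intersection of a branch of $W^u(0)$
with the cross-section. Every nonempty open subset of $\cB$ has a part which flows onto an open subset of
the cross-section. So it contains a point of $W^s(0)$ and a point whose orbit meets the leaf $f(-1)$. The
latter orbit meets the local strong stable manifold of a point of that branch of $W^u(0)$.
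\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:L1} and~\ref{thm:L2}]
Cut off $X$ and $V$ outside a large ball containing $U$ and the forward orbit of $Q$. For small $\eps$,
every solution starting on $Q$ stays in this ball and is carried into $K$ in a fixed time. During this
time $C^1$ norms of densities change by a bounded factor. So Theorem~\ref{thm:L1} follows from
Theorem~\ref{thm:weak}.

For Theorem~\ref{thm:L2}, let $Z_j$ be the $j$-th column of $-S$, and let $q(x) = x$ in the ball. Then
$R(t) = -M(t) S$, and Theorem~\ref{thm:strong} applies. The states used in its proof stay in $K$, so
the cutoff has no effect.
\end{proof}

\end{document}
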